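# Finite big Ramsey degrees imply big Ramsey structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zucker proved that if a Fraïssé structure admits a big Ramsey structure, then its automorphism group has a unique universal completion flow. He asked whether finite big Ramsey degrees already imply the existence of a big Ramsey structure. We prove that they do, for every Fraïssé structure. The proof rests on two new consequences of finite big Ramsey degrees: the automorphism group is Roelcke precompact, and every finite colouring becomes recurrent on a subcopy.

## 1. Introduction

### Definitions

A *Fraïssé structure* $\mathbf K$ is a countably infinite relational structure in which every isomorphism between finite substructures extends to an automorphism. The language may be infinite. Write $G=\operatorname{Aut}(\mathbf K)$, and let $M=\operatorname{Emb}(\mathbf K)$ be the monoid of self-embeddings.

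All colourings have finitely many colours. Let $\mathbf A\subseteq\mathbf K$ be finite and let $y$ be a colouring of $\operatorname{Emb}(\mathbf A,\mathbf K)$. The *restrictions* of $y$ are the colourings $(y\eta)(f)=y(\eta\circ f)$, for $\eta\in M$. The *big Ramsey degree* $T(\mathbf A)$ is the least $d$ such that every such $y$ has a restriction with at most $d$ values. It is $\infty$ if there is no such $d$.

For an expansion $\mathbf K^*$ of $\mathbf K$ and an injection $f$ into $K$, let $\mathbf K^*\cdot f$ be the pullback of $\mathbf K^*$ along $f$.

- $\mathbf K^*$ is a *big Ramsey structure* if, for every finite $\mathbf A\subseteq \mathbf K$, we have $T(\mathbf A)<\infty$ and every restriction of the map $f\mapsto\mathbf K^*\cdot f$ on $\operatorname{Emb}(\mathbf A,\mathbf K)$ has exactly $T(\mathbf A)$ values [Z].
- $\mathbf K^*$ is *recurrent* if for every $\eta\in M$ there is $\theta\in M$ with $\mathbf K^*\cdot(\eta\theta)=\mathbf K^*$ [HZ]. This is called *self-similar* in [M].

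A *$G$-flow* is a compact Hausdorff space with a continuous right $G$-action. The action extends continuously to $M$, which is the left completion of $G$. A point $x$ is a *completion point* if $x\eta$ has dense orbit for every $\eta\in M$. A flow with such a point is a *completion flow*. It is *universal* if it maps onto every completion flow by a continuous equivariant map.

### Previous results

**Theorem (Zucker [Z, Theorem 1.6]).** *Suppose that a Fraïssé structure $\mathbf K$ admits a big Ramsey structure $\mathbf K^*$. Then the orbit closure of $\mathbf K^*$ in the space of expansions of $\mathbf K$ is a universal completion flow of $G$. Any two universal completion flows of $G$ are isomorphic.*

This flow embeds in a countable product of finite sets, so it is metrizable.

Zucker asked whether the hypothesis follows from finiteness of the big Ramsey degrees, and whether it does at least when $G$ is Roelcke precompact [Z, Section 7 and Question 8.6]. The survey of Hubička and Zucker calls the question "wide open" [HZ, Section 3].

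Big Ramsey structures have been constructed for many particular classes, notably all finitely constrained binary free amalgamation classes [B+]. The strongest general results I know are transfer theorems, due to Hubička and Zucker [HZ] and extended by Hu [Hu, Theorem 1.1]. Hu's theorem gives a big Ramsey structure when $\mathbf K$ is bi-embeddable with a reduct of a structure $\mathbf N$ such that:

- the pullback of $\mathbf N$ to $\mathbf K$ induces only finitely many expansions of each finite structure; and
- each of those expansions has big Ramsey degree one in $\mathbf N$.

These theorems do not need homogeneity, but they require the auxiliary structure $\mathbf N$ as input.

### New results

**Theorem A.** *For every Fraïssé structure $\mathbf K$, the following are equivalent.*

1. *$\mathbf K$ has finite big Ramsey degrees.*
2. *$\mathbf K$ admits a big Ramsey structure.*
3. *$\mathbf K$ admits a big Ramsey structure $\mathbf K^*$ such that the expansion of $\mathbf K$ by any finitely many relations of $\mathbf K^*$ is recurrent.*
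4. *$G$ has a metrizable universal completion flow, and every colouring of every $\operatorname{Emb}(\mathbf A,\mathbf K)$ has a restriction that is a completion point of its own orbit closure.*

*In particular, finite big Ramsey degrees alone imply that $G$ has a metrizable universal completion flow, unique up to isomorphism.*

This answers the question in full. The implication (1)⇒(2) also holds for $\omega$-categorical structures that are not homogeneous (Corollary 6.1).

Theorem A is deduced from two further results.

**Theorem B.** *If a Fraïssé structure $\mathbf K$ has finite big Ramsey degrees, then $G$ is Roelcke precompact. If moreover $G$ has finitely many orbits on $K$, then $\mathbf K$ is $\omega$-categorical.*

That infinitely many types of pairs can force infinite degrees was known for particular structures. These include the universal $\omega$-edge-labelled hypergraphs [HKTZ] and Hall's universal group [MT]. Theorem 3.1 shows that infinitely many types of pairs from one orbit always do so. It does not say which substructures have infinite degree, as those papers do.

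Call a colouring $x$ *recurrent* if it is a restriction of each of its restrictions.

**Theorem C.** *If a Fraïssé structure $\mathbf K$ has finite big Ramsey degrees, then every colouring of every $\operatorname{Emb}(\mathbf A,\mathbf K)$ has a recurrent restriction.*

The proofs of Theorems B and C, and of the equivalence of (1)–(3), are self-contained.

## 2. Setting

It is convenient to work with permutation groups. Let $K$ be a countably infinite set and let $G\le\operatorname{Sym}(K)$. Let $M$ be the set of maps $K\to K$ that agree with some element of $G$ on each finite set. It is a monoid of injections, closed under pointwise limits.

An *orbit* means a $G$-orbit in some $K^n$. The monoid $M$ acts coordinatewise and maps each orbit into itself.

Let $\Omega$ be a finite disjoint union of orbits. For a colouring $y$ of $\Omega$ put $(y\eta)(s)=y(\eta s)$. This is a right action of $M$, and $\operatorname{im}(y\eta)\subseteq\operatorname{im}(y)$. Let $\deg\Omega$ be the least $d$ such that every colouring $y$ of $\Omega$ satisfies $|\operatorname{im}(y\eta)|\le d$ for some $\eta\in M$. Put $\deg\Omega=\infty$ if there is no such $d$. We say that $G$ *has finite degrees* if every orbit has finite degree.

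If $G=\operatorname{Aut}(\mathbf K)$ with $\mathbf K$ Fraïssé, then $M=\operatorname{Emb}(\mathbf K)$. The orbit of a tuple with set of entries $A$ is equivariantly identified with $\operatorname{Emb}(\mathbf A,\mathbf K)$. So $G$ has finite degrees exactly when $\mathbf K$ has finite big Ramsey degrees.

We use three elementary facts.

**(F1)** $\deg(\Omega_1\sqcup\Omega_2)\le\deg\Omega_1+\deg\Omega_2$. To see this, reduce the number of colours first on $\Omega_1$ and then on $\Omega_2$.

**(F2)** If $\deg\Omega=d<\infty$, there is a colouring all of whose restrictions have exactly $d$ values. Indeed, by minimality of $d$, some colouring has at least $d$ values in every restriction. Take a restriction of it with at most $d$ values.

**(F3)** If $x$ is recurrent, that is, $x\in x\eta M$ for all $\eta\in M$, then each $x\theta$ is recurrent and has the same image as $x$. Indeed, $x\in x\theta\eta M$ implies $x\theta\in x\theta\eta M$, and $x\in x\theta M$ implies $\operatorname{im}(x)\subseteq\operatorname{im}(x\theta)$.

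## 3. Finitely many orbits on pairs

**Theorem 3.1.** *Let $\Omega$ be an orbit. If $\Omega$ and all orbits in $\Omega^2$ have finite degree, then $\Omega^2$ contains only finitely many orbits.*

Fix an enumeration $\Omega=\{c_0,c_1,\dots\}$ without repetitions; if $\Omega$ is finite there is nothing to prove. Call the orbits in $\Omega^2$ *types*, and write $\operatorname{tp}(a,b)$ for the type containing $(a,b)$. For a type $t$, let $t^{-1}$ be its converse. For $a\in\Omega$ and finite nonempty $F\subseteq\Omega$ put
$$t(a)=\{b:(a,b)\in t\},\qquad t[F]=\bigcap_{a\in F}t(a).$$
The sets $t(a)$ are the orbits on $\Omega$ of the stabilizer $G_a$, and $|t(a)|$ does not depend on $a$.

A set $S\subseteq\Omega$ is *$c$-bounded* if $\{\operatorname{tp}(c,b):b\in S\}$ is finite. For types $u,t$ define the set of types
$$u\circ t=\{\operatorname{tp}(c,b):\ (c,a)\in u\text{ and }(a,b)\in t\text{ for some }a\}.$$

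The following hold for every $\eta\in M$.

**(O1)** $\{\operatorname{tp}(\eta c,b):b\in t[\eta F]\}=\{\operatorname{tp}(c,b):b\in t[F]\}$. This is because $\eta$ agrees with an element of $G$ on $F\cup\{c\}$.

**(O2)** If $c,a\in\eta\Omega$, $(c,a)\in u$ and $s\in u\circ t$, then some $b\in\eta\Omega$ satisfies $(a,b)\in t$ and $(c,b)\in s$. For $\eta=\mathrm{id}$ this follows from transitivity of $G$ on $u$. In general, apply that case to the preimages of $c,a$ and then apply $\eta$.

**Lemma 3.2.** *For each type $t$, the sets $t(a)$ are finite if and only if the sets $t^{-1}(a)$ are finite.*

*Proof.* Let $C(a)$ be the union of the finite $G_a$-orbits in $\Omega$. Its cardinality does not depend on $a$. Each $\eta\in M$ maps $t(a)$ injectively into $t(\eta a)$, and so onto it when these sets are finite. Hence $C(\eta a)\subseteq\eta\Omega$.

Suppose the sets $C(a)$ are infinite, and fix $r\geq1$. We can colour $\Omega$ with $r$ colours so that every $C(a)$ receives all of them: there are countably many requirements, and each can be met at a point not yet coloured. Then every $\eta\Omega$ receives all $r$ colours. Since $r$ is arbitrary, this contradicts $\deg\Omega<\infty$.

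So the sets $C(a)$ all have the same finite size. Let $(a,b)\in t$ with $t(a)$ finite. Then $G_a\cap G_b$ has finite index in $G_a$, so $C(b)\subseteq C(a)$. Therefore $C(b)=C(a)\ni a$, which says that $t^{-1}(b)=G_b\,a$ is finite. The converse is symmetric. ∎

**Lemma 3.3.** *For each type $t$ there is $L_t\ge1$ such that $t[F]$ is $c$-bounded whenever $c\in\Omega$ and $|F|=L_t$.*

*Proof.* Suppose not. Since $G$ is transitive on $\Omega$, for every $c\in\Omega$ and every $L\ge1$ there is then a set $F$ of size $L$ such that $t[F]$ is not $c$-bounded. Fix $r\ge1$. We construct an $r$-colouring of $t$ whose restrictions all have $r$ values. As $r$ is arbitrary, this contradicts $\deg t<\infty$.

For $\ell<\omega$, let $\mathcal F_\ell$ be the family of sets $F\subseteq\Omega$ of size $r(\ell+1)$ for which
$$J_\ell(F)=\{\operatorname{tp}(c_\ell,b):b\in t[F]\}$$
is infinite. The family $\mathcal F_\ell$ is countable, so there is an injective map $j_\ell$ on $\mathcal F_\ell$ with $j_\ell(F)\in J_\ell(F)$. We use the type $j_\ell(F)$ as a code for $F$.

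Fix $b\in\Omega$. For each $\ell$, at most one $F\in\mathcal F_\ell$ satisfies
$$b\in t[F]\quad\text{and}\quad\operatorname{tp}(c_\ell,b)=j_\ell(F).$$
Call it $F_\ell(b)$ if it exists. By recursion on $\ell$, choose pairwise disjoint $r$-element sets $D_\ell(b)\subseteq F_\ell(b)$ for those $\ell$ for which $F_\ell(b)$ exists. This is possible because at most $r\ell$ points have been used before stage $\ell$.

For each such $\ell$, give the $r$ pairs $(a,b)$ with $a\in D_\ell(b)$ the $r$ different colours. Do this for every $b$. No pair is coloured twice. Colour the remaining pairs of $t$ arbitrarily.

Now let $\eta\in M$. Take any $c\in\Omega$ and write $\eta c=c_\ell$. Choose $F'$ of size $r(\ell+1)$ such that $t[F']$ is not $c$-bounded. By (O1), the set $F=\eta F'$ belongs to $\mathcal F_\ell$, and some $b'\in t[F']$ has $\operatorname{tp}(c,b')=j_\ell(F)$. Then $F_\ell(\eta b')=F$. Hence the pairs $(\eta a',\eta b')$ with $a'\in F'$ receive all $r$ colours. ∎

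**Lemma 3.4.** *For all types $u,t$, the set $u\circ t$ is finite.*

*Proof.* Suppose $u\circ t$ is infinite, and fix $(c,a)\in u$. By (O2), $t(a)$ is not $c$-bounded. In particular it is infinite, so all the sets $t^{-1}(b)$ are infinite by Lemma 3.2.

*Step 1: $t\circ t$ is infinite.* Otherwise choose $F_0\subseteq t^{-1}(a)$ of size $\sum_{s\in t\circ t}L_s$. If $b\in t(a)$ and $e\in F_0$, then $\operatorname{tp}(e,b)\in t\circ t$. By the pigeonhole principle, each $b\in t(a)$ lies in $s[F]$ for some $s\in t\circ t$ and some $F\subseteq F_0$ of size $L_s$. There are finitely many such sets $s[F]$, and each is $c$-bounded by Lemma 3.3. So $t(a)$ is $c$-bounded, a contradiction.

List $t\circ t$ without repetitions as $s_0,s_1,\dots$. Put $L=L_t$, and let $P(b)$ be the set of the first $L$ elements of $t^{-1}(b)$ in the enumeration of $\Omega$. From now on $a$ and $c$ are again variables.

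*Step 2: if $\eta\in M$, $c,a\in\eta\Omega$ and $(c,a)\in t$, then for all large $i$ there is $b\in\eta\Omega$ with $(c,b)\in s_i$ and $a\in P(b)$.*

Suppose $b\in t(a)$ and $a\notin P(b)$. Then all elements of $P(b)$ precede $a$, which leaves finitely many possibilities for $P(b)$. Also $b\in t[P(b)]$. By Lemma 3.3, the set
$$\{b\in t(a):a\notin P(b)\}$$
is therefore $c$-bounded. By (O2), for each $i$ there is $b_i\in\eta\Omega\cap t(a)$ with $(c,b_i)\in s_i$. Only finitely many $b_i$ can lie in a $c$-bounded set. This proves Step 2.

*Step 3: $\deg\Omega=\infty$.* Fix $r\geq1$. Colour $b\in\Omega$ by the following subset of $\mathbb Z/r\mathbb Z$:
$$\chi(b)=\{\,i\bmod r:\ (c,b)\in s_i\text{ for some }a\in P(b)\text{ and }c\in P(a)\,\}.$$
There are at most $L^2$ choices of $c$, so $|\chi(b)|\le L^2$.

Let $\eta\in M$, and take $e,c\in\eta\Omega$ with $(e,c)\in t$. Step 2 applied to $(e,c)$ gives $a\in\eta\Omega$ with $c\in P(a)$. In particular $(c,a)\in t$. Step 2 applied to $(c,a)$ gives, for each large $i$, some $b\in\eta\Omega$ with $i\bmod r\in\chi(b)$.

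So the sets $\chi(b)$ with $b\in\eta\Omega$ cover $\mathbb Z/r\mathbb Z$, and $\chi\eta$ has at least $r/L^2$ values. As $r$ is arbitrary, $\deg\Omega=\infty$, contrary to hypothesis. ∎

*Proof of Theorem 3.1.* It remains to use the familiar colouring of an unbounded space by annuli (compare [DLPS]).

Suppose there are infinitely many types. There are only countably many, so by Lemma 3.4 we can choose symmetric relations $E_0\subsetneq E_1\subsetneq\cdots$ with union $\Omega^2$, each a finite union of types, such that
$$(a,b),(b,c)\in E_n\ \Longrightarrow\ (a,c)\in E_{n+1}.$$
Let $\rho(a,b)$ be the least $n$ with $(a,b)\in E_n$. Then $\rho$ is symmetric and $M$-invariant, and
$$\rho(a,c)\le1+\max\{\rho(a,b),\rho(b,c)\}.\tag{1}$$

Fix $o\in\Omega$ and $r\geq1$. Colour $b$ by $\lfloor\rho(o,b)/3\rfloor\bmod r$. Let $\eta\in M$ and $a\in\eta\Omega$. For each $n>\rho(o,a)+1$ there is $b\in\eta\Omega$ with $\rho(a,b)=n$, because $E_n\setminus E_{n-1}$ contains a type. Two applications of (1) give
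$$n-1\le\rho(o,b)\le n+1.$$
If $n=3j+1$, then $b$ has colour $j\bmod r$. So $\eta\Omega$ receives all $r$ colours. As $r$ is arbitrary, this contradicts $\deg\Omega<\infty$. ∎

**Corollary 3.5.** *If $G$ has finite degrees, then the product of any two orbits is a finite union of orbits.*

*Proof.* Given orbits $Ga$ and $Gb$, let $\Omega=G(a,b)$. The map $((a_1,b_1),(a_2,b_2))\mapsto(a_1,b_2)$ is an equivariant surjection from $\Omega^2$ onto $Ga\times Gb$. Apply Theorem 3.1. ∎

*Proof of Theorem B.* Roelcke precompactness means that for every identity neighbourhood $U$ there is a finite $F\subseteq G$ with $UFU=G$. The stabilizers $G_a$ of tuples form a base at the identity. The double cosets of $G_a$ correspond to the orbits in $(Ga)^2$, and there are finitely many of these by Theorem 3.1.

If $K$ is a finite union of orbits, then so is every $K^n$, by Corollary 3.5 and induction. By the Ryll-Nardzewski theorem, $\mathbf K$ is $\omega$-categorical. ∎

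## 4. Recurrent restrictions

The following theorem contains Theorem C.

**Theorem 4.1.** *Suppose $G$ has finite degrees, and let $\Omega$ be a finite disjoint union of orbits. Then every colouring $y$ of $\Omega$ has a recurrent restriction.*

Fix a finite set $C$ containing the colours of $y$. Enumerate $K=\{v_0,v_1,\dots\}$, and put
$$\bar v_k=(v_0,\dots,v_{k-1}),\qquad M_k=\{\eta\in M:\eta\bar v_k=\bar v_k\}.$$
These are monoids, with $M=M_0\supseteq M_1\supseteq\cdots$. Call $z,z'\in C^\Omega$ *$k$-compatible* if $zM_k\cap z'M_k\ne\varnothing$.

**Lemma 4.2.** *For each $k$ there is a finite bound on the size of pairwise $k$-incompatible subsets of $C^\Omega$.*

*Proof.* Let $H=G\bar v_k$. By Corollary 3.5, $H\times\Omega$ is a finite disjoint union of orbits. By (F1) it has finite degree $D$. For each $a\in H$ choose $g_a\in G$ with $g_aa=\bar v_k$.

Let $z_1,\dots,z_N\in C^\Omega$, where $N>|C|^D$. Colour $H\times\Omega$ by
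$$Z(a,s)=\bigl(z_1(g_as),\dots,z_N(g_as)\bigr).$$
Choose $h\in M$ such that $Zh$ has at most $D$ values. Put $a=h\bar v_k$ and $\eta=g_ah$. Then $\eta\in M_k$, and for all $s\in\Omega$,
$$\bigl((z_1\eta)(s),\dots,(z_N\eta)(s)\bigr)=(Zh)(\bar v_k,s).$$
So there is a partition of $\Omega$ into at most $D$ cells such that every $z_i\eta$ is constant on each cell. At most $|C|^D$ members of $C^\Omega$ have this property. Hence $z_i\eta=z_j\eta$ for some $i\ne j$. ∎

For each $k$, fix a pairwise $k$-incompatible set $\mathcal E_k\subseteq C^\Omega$ of the largest possible size. It has two properties.

**(a)** *Every $z\in C^\Omega$ is $k$-compatible with a member of $\mathcal E_k$.* Otherwise we could add $z$ to $\mathcal E_k$.

**(b)** *If $e\in\mathcal E_k$ and $z_1,\dots,z_n\in eM_k$, then $z_1M_k\cap\dots\cap z_nM_k\ne\varnothing$.*

To prove (b), first let $n=2$. Since $z_iM_k\subseteq eM_k$, both $z_1$ and $z_2$ are $k$-incompatible with every member of $\mathcal E_k\setminus\{e\}$. If they were also $k$-incompatible with each other, replacing $e$ by $z_1,z_2$ would give a larger pairwise $k$-incompatible set. The general case follows by induction, replacing $z_1,z_2$ by an element of $z_1M_k\cap z_2M_k$.

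**Lemma 4.3.** *For every $e\in\mathcal E_k$ there is $e'\in\mathcal E_{k+1}$ such that*
$$zM_k\cap e'M_{k+1}\neq\varnothing\quad\text{for all }z\in eM_k.$$

*Proof.* Otherwise, for each $e'\in\mathcal E_{k+1}$ choose $z_{e'}\in eM_k$ with $z_{e'}M_k\cap e'M_{k+1}=\varnothing$. Since $\mathcal E_{k+1}$ is finite, (b) gives a colouring $z$ lying in all the sets $z_{e'}M_k$. For every $e'$, the set $zM_{k+1}\subseteq z_{e'}M_k$ is then disjoint from $e'M_{k+1}$. This contradicts (a) for $k+1$. ∎

*Proof of Theorem 4.1.* By (a), choose $e_0\in\mathcal E_0$ with $yM\cap e_0M\ne\varnothing$. Given $e_k\in\mathcal E_k$, let $e_{k+1}\in\mathcal E_{k+1}$ be as in Lemma 4.3. The sequence $(e_k)$ is now fixed.

Let $z_0\in e_0M$ be arbitrary. By the choice of $(e_k)$, we can recursively find $\eta_k\in M_k$ such that
$$z_{k+1}:=z_k\eta_k\in e_{k+1}M_{k+1}.$$
Put $\xi_k=\eta_0\eta_1\cdots\eta_{k-1}$, so that $z_k=z_0\xi_k$. For $l\ge k$, the maps $\xi_l$ and $\xi_k$ agree on $v_0,\dots,v_{k-1}$. So $(\xi_k)$ converges pointwise to some $\xi\in M$.

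If all entries of $s\in\Omega$ lie in $\{v_0,\dots,v_{k-1}\}$, then
$$(z_0\xi)(s)=(z_0\xi_k)(s)=z_k(s)=e_k(s).$$
The last equality holds because $z_k\in e_kM_k$ and $M_k$ fixes $s$. Thus the colouring $x=z_0\xi$ is determined by the sequence $(e_k)$ and does not depend on $z_0$. We have found a single colouring $x$ such that
$$x\in z_0M\quad\text{for every }z_0\in e_0M.\tag{2}$$

Taking $z_0\in yM\cap e_0M$ in (2) shows that $x\in yM\cap e_0M$. For any $\eta\in M$ we may therefore take $z_0=x\eta$ in (2), which gives $x\in x\eta M$. So $x$ is a recurrent restriction of $y$. ∎

## 5. Proof of Theorem A

We build the expansion in finite stages, using recurrence to keep the earlier stages unchanged. Hu [Hu], building on [HZ], also proceeds by finite stages, with recurrence obtained from an auxiliary Ramsey expansion. Here it comes from Theorem 4.1.

**Proposition 5.1.** *Suppose $G$ has finite degrees. Let $\Omega_0,\Omega_1,\dots$ be nonempty finite unions of orbits, and put $d_i=\deg\Omega_i$. Then there are colourings $x_i$ of $\Omega_i$ such that:*

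1. *every restriction of $x_i$ has exactly $d_i$ values;*
2. *for each $n$, the colouring $x_{<n}=x_0\sqcup\dots\sqcup x_{n-1}$ of $\Omega_0\sqcup\dots\sqcup\Omega_{n-1}$ is recurrent;*
3. *if $\pi:\Omega_i\to\Omega_j$ is $M$-equivariant, then $x_j(\pi s)$ is determined by $x_i(s)$.*

*Proof.* Suppose $x_{<n}$ has been constructed and is recurrent. For $n=0$ it is the empty colouring. By (F2), choose a colouring $y$ of $\Omega_n$ all of whose restrictions have exactly $d_n$ values.

By Theorem 4.1, there is $\eta\in M$ such that $(x_{<n}\sqcup y)\eta$ is recurrent. Since $x_{<n}$ is recurrent, there is $\theta\in M$ with $x_{<n}\eta\theta=x_{<n}$. Put $x_n=y\eta\theta$. Then
$$x_{<n}\sqcup x_n=(x_{<n}\sqcup y)\eta\theta,$$
which is recurrent by (F3). This gives items 1 and 2.

For item 3, consider the colouring $w(s)=(x_i(s),x_j(\pi s))$ of $\Omega_i$. Choose $\eta$ such that $w\eta$ has at most $d_i$ values. By item 2, there is $\theta$ with $x_i\eta\theta=x_i$ and $x_j\eta\theta=x_j$. Equivariance of $\pi$ gives $w\eta\theta=w$, so $w$ itself has at most $d_i$ values. Its first coordinate already has $d_i$ values, and therefore determines the second. ∎

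**(1)⇒(3).** Let $\mathbf B_0,\mathbf B_1,\dots$ represent the isomorphism types of nonempty finite substructures of $\mathbf K$. Let the tuple $\bar b_i$ enumerate $B_i$. Apply Proposition 5.1 to $\Omega_i=\operatorname{Emb}(\mathbf B_i,\mathbf K)$. Define $\mathbf K^*$ by adding, for each $i$ and each $c\in\operatorname{im}(x_i)$, the relation
$$S_{i,c}=\{f(\bar b_i):f\in\Omega_i,\ x_i(f)=c\}.$$

Let $f\in\Omega_i$. The structure $\mathbf K^*\cdot f$ determines $x_i(f)$, which is the unique $c$ such that $S_{i,c}(\bar b_i)$ holds in it.

Conversely, a tuple satisfies $S_{j,c}$ in $\mathbf K^*\cdot f$ exactly when it equals $h(\bar b_j)$ for some $h\in\operatorname{Emb}(\mathbf B_j,\mathbf B_i)$ with $x_j(f\circ h)=c$. Each map $f\mapsto f\circ h$ is $M$-equivariant. By item 3 of the proposition, $x_i(f)$ determines $\mathbf K^*\cdot f$.

So $f\mapsto\mathbf K^*\cdot f$ and $x_i$ induce the same partition of $\Omega_i$. By item 1, $\mathbf K^*$ is a big Ramsey structure.

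Finally, a self-embedding $\zeta$ with $x_{<n}\zeta=x_{<n}$ preserves and reflects all the relations $S_{i,c}$ with $i<n$. By item 2, the expansion of $\mathbf K$ by any finitely many of the new relations is recurrent.

**(3)⇒(2)⇒(1)** hold by definition.

**(1)⇒(4).** By (2) and Zucker's theorem, $G$ has a metrizable universal completion flow, unique up to isomorphism. By Theorem C, each colouring has a recurrent restriction $x$. For every $\eta\in M$ we have $x\in x\eta M\subseteq\overline{x\eta G}$. So $x$ is a completion point of $\overline{xG}$.

**(4)⇒(1).** Fix a finite $\mathbf A\subseteq\mathbf K$, with inclusion map $\iota\in H=\operatorname{Emb}(\mathbf A,\mathbf K)$. Let $S(G)$ be the Samuel compactification of $G$. It is a $G$-flow and a semigroup, and it acts on every $G$-flow compatibly with maps of flows. We use the following facts from [Z].

- Every completion flow is a factor of a completion flow of the form $Y=uS(G)\subseteq S(G)$, with $u$ idempotent. This is its *lift* [Z, Proposition 3.2 and Lemma 3.4].
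- The map $g\mapsto g\circ\iota$ extends to a continuous map $\pi:S(G)\to\beta H$, and $\pi(Y)$ is finite for every closed metrizable $Y\subseteq S(G)$ [Z, Section 2.3].

By continuity, for a colouring $w$ of $H$ and $p\in S(G)$, the colour $(wp)(\iota)$ is the limit of $w$ along the ultrafilter $\pi(p)$.

Let $X$ be a metrizable universal completion flow, and let $Y=uS(G)$ be its lift. By universality $Y$ is a factor of $X$, so $Y$ is metrizable. Hence $d=|\pi(Y)|$ is finite. Since $Y$ maps onto $X$, it is also universal.

Given a colouring of $H$, use (4) to choose a restriction $z$ that is a completion point of $\overline{zG}$. Let $\varphi:Y\to\overline{zG}$ be a surjective map of flows. For $p\in Y$ we have $\varphi(p)=\varphi(up)=\varphi(u)p$, so $\varphi(p)(\iota)$ depends only on $\pi(p)$. Every value of $z$ has the form $(zg)(\iota)$ with $g\in G$, and hence the form $\varphi(p)(\iota)$ with $p\in Y$. So $z$ has at most $d$ values. Therefore $T(\mathbf A)\le d$. ∎

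## 6. Structures that are not homogeneous

The definitions of big Ramsey degree and big Ramsey structure make sense for any relational structure.

**Corollary 6.1.** *Every countably infinite $\omega$-categorical structure $\mathbf L$ in a countable relational language with finite big Ramsey degrees admits a big Ramsey structure.*

*Proof.* By Saracino's theorem [S], the theory of $\mathbf L$ has an $\omega$-categorical model companion. Let $\mathbf K$ be its countable model. Every model of either theory embeds in a model of the other. By the Löwenheim–Skolem theorem and $\omega$-categoricity, there are embeddings $\alpha:\mathbf L\to\mathbf K$ and $\beta:\mathbf K\to\mathbf L$.

The two structures have the same big Ramsey degrees. Indeed, if $y$ colours $\operatorname{Emb}(\mathbf A,\mathbf K)$ and $y\alpha\eta$ has at most $d$ values for some $\eta\in\operatorname{Emb}(\mathbf L)$, then so does $y\alpha\eta\beta$. The other direction is symmetric.

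By model completeness, every self-embedding of $\mathbf K$ is elementary. By $\omega$-categoricity, it therefore agrees with an automorphism on each finite set. So $\operatorname{Emb}(\mathbf K)$ is the monoid $M$ of Section 2 for $G=\operatorname{Aut}(\mathbf K)$.

Each $\operatorname{Emb}(\mathbf A,\mathbf K)$ is a finite union of orbits, and each orbit is identified with an invariant subset of such a set. So $G$ has finite degrees. The proof of (1)⇒(3) now applies word for word and gives a big Ramsey structure $\mathbf K^*$ for $\mathbf K$.

Put $\mathbf L^*=\mathbf K^*\cdot\alpha$. The map $f\mapsto\mathbf L^*\cdot f$ has at most $T(\mathbf A)$ values on $\operatorname{Emb}(\mathbf A,\mathbf L)$. Its restriction by any $\eta\in\operatorname{Emb}(\mathbf L)$ has at least $T(\mathbf A)$ values, because $\alpha\eta\beta\in\operatorname{Emb}(\mathbf K)$. So $\mathbf L^*$ is a big Ramsey structure for $\mathbf L$. ∎

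**Remaining questions.** Theorem A gives recurrence for any finitely many relations of $\mathbf K^*$ at a time. I do not know whether all of $\mathbf K^*$ can always be made recurrent. I also do not know whether the second clause of condition (4) can be omitted; compare [Z, Question 8.7].
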